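\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}

\title{Exponential decay in the loop $O(n)$ model near full packing via color swapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the loop $O(n)$ model on the hexagonal lattice, a collection of disjoint loops receives weight $n$ for each loop and $x$ for each edge. Loop lengths are conjectured to have exponential tails whenever $n>2$, but for large $x$ this has been proved only when $n$ is large. We prove it for every real $n>2$ in the fully packed model $x=\infty$, and for all sufficiently large finite $x$. The bound holds on average over large domains and, for finite $x$, in every periodic Gibbs measure. By swapping colors along alternating walks in an associated three-coloring, we obtain a Gaussian bound on its height function. We then show that if long loops were common, they could be reflected and reconnected into a surface tall enough to violate this bound.
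\end{abstract}

\section{Introduction}

The loop $O(n)$ model was introduced by Domany, Mukamel, Nienhuis, and Schwimmer \cite{DMNS} as a relative of the spin $O(n)$ model. Nienhuis \cite{N} predicted critical behavior for $n\le 2$. For $n>2$, loop lengths are conjectured to decay exponentially at every edge weight $x\in(0,\infty]$; see \cite{DPSS,PS}. The fully packed case $x=\infty$ goes back to Baxter's work on three-colorings \cite{Bax}, and there the threshold $n=2$ is predicted in \cite{BN,KGN}. Duminil-Copin, Peled, Samotij, and Spinka \cite{DPSS} proved the conjecture for all $x$ when $n$ is sufficiently large. Glazman and Manolescu \cite{GM} proved exponential decay for $n>1$ and $x<1/\sqrt3+\eps(n)$. To our knowledge, exponential decay at large $x$, including $x=\infty$, has remained open for the other values of $n>2$.

Our starting point is a method that Keating \cite{K} used for LLT polynomials. In a colored vertex model, he follows a walk that alternates between two colors and swaps the colors along it. A count of left and right turns shows that the change in weight does not depend on the detailed shape of the walk. We apply this to each of the three pairs of colors in Baxter's model. Each pair reflects the height at a point across a line, with a known change in weight, and the three reflections together confine the height.

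Write $\C_u$ for the component of the loop configuration containing the vertex $u$, and $|\C_u|$ for its number of vertices. The other terms below are defined in Section \ref{sect:model}.

\begin{thm}\label{thm:main}
For every $n>2$ there are $x_0<\infty$ and $C,c>0$ with the following property. Let $x\in[x_0,\infty]$, and let $H_1,H_2,\ldots$ be domains with $|\partial H_R|/|H_R|\to0$. If $x<\infty$, let the boundary conditions $\xi_R$ be arbitrary. If $x=\infty$, let the domains have type $0$ and ground state boundary conditions. Then for every $k$,
\[
\limsup_{R\to\infty}\frac1{|H_R|}\sum_{u\in H_R}\PP^{\xi_R}_{H_R}\big(|\C_u|\ge k\big)\le Ce^{-ck}.
\]
\end{thm}

Some restriction is needed at $x=\infty$, where the boundary can force a unique configuration with long loops \cite{DPSS}. For finite $x$ we also get a bound at each vertex in infinite volume.

\begin{thm}\label{thm:gibbs}
Let $n>2$ and $x_0\le x<\infty$. Every periodic Gibbs measure $\mu$ satisfies
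\[
\mu\big(|\C_u|\ge k\big)\le Ce^{-ck}
\]
for all $u$ and $k$. In particular, there are almost surely no infinite paths.
\end{thm}

We do not treat intermediate values of $x$. Also, unlike the large $n$ bound of \cite{DPSS}, Theorem \ref{thm:main} is not uniform over the vertices of a finite domain.

Several ingredients have earlier sources. The turning weights are due to Baxter \cite{Bax} (see also \cite{BKW}), and the vector height appears in \cite{KGN}. Ray and Spinka \cite{RS}, building on \cite{GP}, played two biased loop decompositions of the six-vertex model against each other. Theirs is the closest argument we know to Section \ref{sect:swap}; see \cite{BF} for exact formulas in that setting. Chessboard estimates come from \cite{FILS}, and were applied to general periodic Gibbs measures in \cite{BK,HP}. We patch height functions as in \cite{Th,CKP}. We prove the versions of these tools that we need.

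The paper is arranged as follows. Section \ref{sect:model} defines the loop model and its vertex model. Section \ref{sect:swap} describes the swapping algorithm and proves the Gaussian bound. In Section \ref{sect:tiles} we turn long paths into periodic configurations with a nonzero slope. In Section \ref{sect:pyramid} we assemble these into a pyramid, and deduce that long paths are very unlikely at some scale. Section \ref{sect:decay} completes the proofs, apart from a chessboard estimate for triangles, which is proved in Appendix A.

\section{The loop $O(n)$ model}\label{sect:model}

Throughout, $n=e^\lambda+e^{-\lambda}$ with $\lambda>0$, and $y=1/x\ge0$.

Let $\T$ be the triangular lattice generated by $(1,0)$ and $(1/2,\sqrt3/2)$. We call its elements {\em points}. The {\em vertices} of the hexagonal lattice are the unit triangles of $\T$, and its {\em edges} join adjacent triangles, so each point is the center of a hexagon. Upward triangles are black and downward triangles are white. Each point $v$ has a {\em class} $\kappa(v)\in\Z/3\Z$, which is $0$ at the origin and increases by one counterclockwise around each black triangle. Classes are preserved by translations in $3\T$ and by reflections in the lines of $\T$.

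A {\em loop configuration} is a set of occupied edges in which every vertex has degree $0$ or $2$. It is {\em fully packed} if all degrees are $2$. The {\em ground state} $\omega^*$ consists of the hexagons around the points of class $0$.

For a set $U$ of vertices, $\partial U$ is the set of edges with exactly one endpoint in $U$. A {\em domain} $H$ is the set of vertices enclosed by a simple cycle $\gamma$ of $\T$. It has {\em type $0$} if $\gamma$ avoids the points of class $0$, in which case $\partial H$ is vacant in $\omega^*$. Given a loop configuration $\xi$, consider the configurations $\omega$ that agree with $\xi$ on every edge having an endpoint outside $H$, and set
\[
\PP^\xi_H(\omega)=\frac{y^{I(\omega)}\,n^{L(\omega)}}{Z^\xi_H}.
\]
Here $I$ counts the vertices of $H$ of degree $0$, $L$ counts the finite loops meeting $H$, and $0^0=1$. For $y>0$ this is the usual measure with weight $x$ per edge. We call $(H,\xi)$ {\em admissible} if $y>0$, or if $y=0$, $H$ has type $0$, and $\xi=\omega^*$. A {\em Gibbs measure} has the $\PP^\xi_H$ as its conditional distributions. It is {\em periodic} if it is invariant under a subgroup of finite index in $\T$.

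\subsection{The vertex model}

Give each edge one of three states: vacant, or occupied with one of two directions. A vertex has weight $y$ if its three edges are vacant. It has weight $e^{\lambda/6}$ or $e^{-\lambda/6}$ if one edge is vacant and the other two form a directed left or right turn, respectively. All other vertices have weight $0$.

Along a simple closed curve in the plane the tangent turns through $\pm2\pi$. So for a counterclockwise loop
\begin{equation}\label{eq:turns}
\#(\text{left turns})-\#(\text{right turns})=6,
\end{equation}
and the two directions of a loop have total weight $n$. On a torus, a noncontractible loop has equally many left and right turns, so each direction has weight $1$. The two directions of an open path have reciprocal weights, whose sum is at least $2$.

For a finite set $U$ of vertices, let $Z(U)$ be the product of the weights of its vertices, summed over the states of all edges meeting $U$. For disjoint sets, $Z(U\cup U')\le Z(U)Z(U')$. We let a reflection in a line of $\T$ act by reflecting the configuration and reversing all arrows. This preserves the weights and fixes the states of the edges crossing the line.

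Fix $\ell\ge1$ and an upward lattice triangle $\Delta$ of side $\ell$ with a corner at the origin. It contains $\ell^2$ vertices. The reflections in its sides generate a group $G_\ell$, which contains the translations $3\ell\T$. The images of $\Delta$ are called {\em blocks}. They form a grid on which $G_\ell$ acts simply transitively.

A {\em label} is a nonnegative function of the states of the edges meeting $\Delta$, and we use $G_\ell$ to transport it to any block. Write $Z(U;(f_T))$ for the partition function with an extra factor $f_T$ for each block $T\subseteq U$, and $Z(U;f)$ if all labels equal $f$. Define
\begin{equation}\label{eq:pressure}
p_\ell(f)=\inf_{m\ge1}\frac1{m^2}\log Z(m\Delta;f).
\end{equation}
Since the images of $m\Delta$ under $G_{m\ell}\subseteq G_\ell$ tile the plane, submultiplicativity shows that this infimum is also the limit. In particular $p_\ell(1)=\ell^2F$, where $F=p_1(1)$ is the free energy per vertex.

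\begin{prop}\label{prop:chess}
Fix $y$, $\ell$, a finite set of labels, and a real number $q(f)\ge p_\ell(f)$ for each of them. For every $\eps>0$ there is $C_\eps$ such that, for all finite $U$ and all labelings from this set,
\[
\log Z(U;(f_T))\le\sum_{T\subseteq U}q(f_T)+\eps|U|+C_\eps|\partial U|.
\]
\end{prop}

The proof is in Appendix A. We record two consequences:
\begin{align}
\log Z(U)&\le(F+\eps)|U|+C_\eps|\partial U|,\label{eq:upper}\\
p_\ell(1_{A_1\cup\cdots\cup A_D})&\le\log D+\max_d p_\ell(1_{A_d}).\label{eq:union}
\end{align}
For the second, bound the indicator by $\sum_d1_{A_d}$ in each block of $m\Delta$, expand into $D^{m^2}$ terms, and let $m\to\infty$.

\section{Color Swapping Algorithm}\label{sect:swap}

In this section $y=0$. Give an edge color $0$ if it is vacant, color $1$ if it is directed from black to white, and color $2$ otherwise. Colors are read modulo $3$. The configurations of nonzero weight become the colorings in which every vertex meets all three colors. A left turn occurs at a black vertex exactly when the colors $0,1,2$ appear counterclockwise around it, and at a white vertex exactly when they appear clockwise. Therefore
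\begin{equation}\label{eq:cyclic}
\text{adding a constant to all colors preserves the weight of every vertex.}
\end{equation}

A coloring has a {\em vector height} $a=(a_0,a_1,a_2)$, defined on points up to an additive constant. A step that increases the class and crosses an edge of color $c$ changes $a$ by $\e_{c+2}-\e_{c+1}$, where $\e_0,\e_1,\e_2$ is the standard basis of $\Z^3$. These changes sum to zero around each unit triangle.

Let $H$ be a domain of type $0$. We sample a coloring in proportion to its weight, with all edges of $\partial H$ colored $0$. By (\ref{eq:turns}), the edges of colors $1$ and $2$ have law $\PP^{\omega^*}_H$. We may normalize $a$ so that $a(v)=\e_{\kappa(v)}$ on $\gamma$. Then
\[
a_0+a_1+a_2=1\quad\text{at every point.}
\]

We modify a coloring as follows.
\begin{enumerate}
\item Choose a color $i$ and an edge of another color.
\item Extend this edge in both directions using the colors $i+1$ and $i+2$ alternately. Direct the edges of color $i+1$ from black to white, and those of color $i+2$ from white to black. The result is a {\em walk of type $i$}. It is either closed or ends at two edges of $\partial H$.
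\item If the walk is closed, swap its two colors.
\end{enumerate}
A swap reverses the walk and leaves the other walks of type $i$ alone. Put $\alpha_i=2\e_i-\e_{i+1}-\e_{i+2}$.

\begin{lem}\label{lem:swap}
The coordinate $a_i$ is unchanged across edges of color $i$, and increases by one when a walk of type $i$ is crossed from its right to its left. Swapping a clockwise closed walk of type $i$ multiplies the weight by $e^{2\lambda}$. It adds $\alpha_i$ to $a$ at the enclosed points and does not change $a$ elsewhere.
\end{lem}
\begin{proof}
A step that increases the class crosses an edge directed from black to white from its right to its left. Hence crossing a walk of type $i$ from right to left changes $a$ by $\e_i-\e_{i+2}$ at an edge of color $i+1$, and by $\e_i-\e_{i+1}$ at an edge of color $i+2$. The change across an edge of color $i$ does not involve $\e_i$. This gives the first claim.

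On entering a clockwise walk we subtract one of these two vectors, and after the swap we add the other. Their sum is $\alpha_i$. Finally, by (\ref{eq:cyclic}) the weights along the walk can be computed from its own turns. By (\ref{eq:turns}), their product changes from $e^{-\lambda}$ to $e^\lambda$.
\end{proof}

\begin{example}
Direct all hexagons of $\omega^*$ counterclockwise. Then $a(v)=\e_{\kappa(v)}$ everywhere, and the hexagon around a point of class $i$ is a walk of type $i$. Swapping the hexagon around the origin changes $a(0)$ from $(1,0,0)$ to $(-1,1,1)$ and multiplies the weight by $e^{-2\lambda}$.
\end{example}

\begin{prop}\label{prop:gauss}
For every domain of type $0$, every point $v$ inside it, and every $b\in\Z^3$ with coordinate sum $1$,
\[
\PP(a(v)=b)\le e^{-\lambda(|b|^2-1)},
\]
where $|b|$ is the Euclidean norm.
\end{prop}
\begin{proof}
Suppose that $b_i=-k<0$, and put $b'=b+k\alpha_i$. We claim that
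\begin{equation}\label{eq:reflect}
\PP(a(v)=b)\le e^{-2\lambda k}\,\PP(a(v)=b').
\end{equation}
Condition on the coloring up to swaps of closed walks of type $i$. By Lemma \ref{lem:swap}, these walks are independently counterclockwise with probability $e^\lambda/n$. Suppose that $N$ of them surround $v$, and let $t$ be the number of these that are counterclockwise. Then
\[
a_i(v)=\beta+2t-N,
\]
where $\beta$ is fixed by the conditioning, and increasing $t$ by one adds $\alpha_i$ to $a(v)$.

As a function of $v$, the number $\beta$ changes only across walks of type $i$ that end on $\partial H$. These are disjoint crosscuts of the disc bounded by $\gamma$, so each region they cut out contains a point of $\gamma$. At such a point $\beta=a_i\in\{0,1\}$. Thus $\beta\ge0$ everywhere.

If some value $t$ gives $a(v)=b$, then $t+k$ gives $b'$, and $t+(t+k)=N-\beta\le N$. It follows that $\binom Nt\le\binom N{t+k}$. The conditional probability of $t$ is proportional to $\binom Nte^{2\lambda t}$, so (\ref{eq:reflect}) follows.

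Since the other two coordinates of $b$ sum to $1+k$, we have $|b'|^2=|b|^2-2k$. So (\ref{eq:reflect}) says that $e^{\lambda|b|^2}\PP(a(v)=b)$ does not decrease when $b$ is replaced by $b'$. Repeat this as long as some coordinate is negative. The norm decreases at each step, so we end at one of $\e_0,\e_1,\e_2$, where the quantity is at most $e^\lambda$.
\end{proof}

The function $\eta=a_2-a_1$ depends only on the undirected loops. A step that increases the class changes it by $2$ across a vacant edge and by $-1$ across an occupied edge. Since $\eta^2\le2|a|^2$, summing Proposition \ref{prop:gauss} gives the following.

\begin{cor}\label{cor:tail}
There is $C=C(n)$ such that $\PP^{\omega^*}_H(\eta(v)\ge M)\le Ce^{-\lambda M^2/4}$ for all domains $H$ of type $0$, all points $v$ inside $H$, and all $M\ge0$.
\end{cor}

From now on, a {\em height function} is a function $\eta\equiv-\kappa\pmod3$ that changes by $2$ or $-1$ along each step that increases the class. Up to adding multiples of $3$, height functions correspond bijectively to fully packed configurations. The maximum and minimum of two height functions are height functions, because their increments lie in $[-1,2]$ and have the correct residue. The ground state has the height function $\eta^*$ with values $0,-1,1$ on the classes $0,1,2$.

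\section{Building tiles}\label{sect:tiles}

For $W$ a multiple of $3$, let $\Pi_W$ be the rhombus spanned by $(W,0)$ and $(W/2,\sqrt3W/2)$. It has $2W^2$ vertices. Gluing opposite sides gives the torus $\mathbb R^2/W\T$.

\begin{definition}
A {\em tile} is a rhombus $\Pi_W$ with a choice of occupied edges in $\partial\Pi_W$ that agrees on opposite sides. A {\em filling} is a loop configuration in $\Pi_W$ with this boundary. Its weight is $y^In^L$, where $L$ counts only the loops contained in $\Pi_W$. If the fillings have total weight $\mathcal Z>0$, the {\em cost} of the tile is $F-(2W^2)^{-1}\log\mathcal Z$.
\end{definition}

When $y=0$, repeating one filling periodically gives a height function at bounded distance from a linear function $v\mapsto s\cdot v$. The vector $s$ depends only on the tile, and we call it the {\em slope}.

\begin{lem}\label{lem:torus}
Let $A$ be an event determined by the undirected configuration of $\Delta$, and let $W=3m\ell$. There is a $G_{m\ell}$-invariant choice of occupied edges across the sides of the images of $m\Delta$ with the following property. The configurations on the torus that respect this choice and satisfy $A$ in every block have
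\[
\sum y^In^L\ge 3^{-18W}\exp\big(18m^2p_\ell(1_A)\big).
\]
\end{lem}
\begin{proof}
There are $3^W$ choices of directed states on $\partial(m\Delta)$. By (\ref{eq:pressure}), one of them contributes at least $3^{-W}\exp(m^2p_\ell(1_A))$ to $Z(m\Delta;1_A)$. Transport it by $G_{m\ell}$. Adjacent triangles receive the same states on their common side, so we may fill the $18$ triangles of the torus independently. When we forget the directions, each loop contributes $n$ or $2$, and hence at most $n$.
\end{proof}

At most $2W$ loops on the torus cross the boundary of $\Pi_W$. Taking $\ell=1$ and $A$ trivial, we get tiles of cost at most $O(1/W)$, which we call {\em flat}. For $y=0$ they have slope zero. Indeed, the mirror images of a single filling of $m\Delta$ have a height function that is invariant under $G_m$.

\begin{lem}\label{lem:clamp}
Let $H$ have type $0$, and let $d(v)$ be the graph distance from $v$ to $\gamma$. Given a height function $\eta^\circ$, there is a height function that equals $\eta^*$ on and outside $\gamma$, and equals $\eta^\circ$ at all enclosed points where $|\eta^\circ|<d$.
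\end{lem}
\begin{proof}
Assign length $2$ to steps that increase the class and length $1$ to the reverse steps, and let $D(v,v')$ be the resulting directed distance. Put
\[
\eta^+(v)=\min_{v'}\big(\eta^*(v')+D(v',v)\big),\qquad\eta^-(v)=\max_{v'}\big(\eta^*(v')-D(v,v')\big),
\]
where $v'$ runs over the points on and outside $\gamma$. These are height functions that agree with $\eta^*$ at those points, and $\pm\eta^\pm\ge d-1$ inside. Take $\max\{\eta^-,\min\{\eta^+,\eta^\circ\}\}$.
\end{proof}

\begin{lem}\label{lem:lower}
Fix $y\ge0$ and $\eps>0$. There is $C_\eps$ such that $\log Z^\xi_H\ge(F-\eps)|H|-C_\eps|\partial H|$ for all admissible $(H,\xi)$.
\end{lem}
\begin{proof}
Take a flat tile with $W$ large. If $y=0$, apply Lemma \ref{lem:clamp} to one of its periodic height functions, which is bounded. All but $O(|\partial H|)$ vertices of the resulting configuration lie in copies of the tile. We refill these independently. As $n>1$, ignoring the loops that are not inside a copy only lowers the weight, and the bound follows.

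If $y>0$, write $\xi$ as the set of edges separating opposite signs in an assignment of signs to the points. The translates of the closed rhombus $\Pi_W$ by $(W+1)\T$ are disjoint. In each translate strictly inside $\gamma$, we can produce any filling by changing the signs of its points. There remain $O(|H|/W)+O_W(|\partial H|)$ vertices, each contributing at least $\min(1,y)$.
\end{proof}

\subsection{Tiles with nonzero slope}

Let $T$ be a lattice triangle of side $\ell\ge2$. The vertices of $T$ that touch a side $\sigma$ form a zigzag path, the {\em row} of $\sigma$. Every second vertex of the row, including both ends, has an edge crossing $\sigma$. We call these vertices the {\em gates} of $\sigma$, and these edges its {\em exits}.

\begin{definition}
The event $Y(T)$ is that some occupied path with all its vertices in $T$ contains a gate of each of the three sides. We write $Y=Y(\Delta)$.
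\end{definition}

Let $v$ be a point on the boundary of $T$. The hexagon around $v$ has four edges meeting $T$, or two if $v$ is a corner. If they are alternately occupied and vacant, a {\em flip at $v$} exchanges the two states on these edges. A flip preserves the degrees of all vertices of $T$.

\begin{lem}\label{lem:port}
In a fully packed configuration of $T$, let $P$ be an occupied path in $T$ from a vertex $u$ to a gate $w\ne u$ of $\sigma$. Suppose that either
\begin{enumerate}
\item[(i)] $u$ is not in the row of $\sigma$, or
\item[(ii)] $u$ has an occupied edge $E$ crossing a side other than $\sigma$.
\end{enumerate}
After at most one flip at a point of $\sigma$, the path $P$ is still occupied and continues within $T$ to an occupied exit of $\sigma$. In case (ii), $E$ also remains occupied.
\end{lem}
\begin{proof}
Follow the path beyond $w$, starting with $g=w$. If the exit of $\sigma$ at $g$ is occupied, we are done. If it is vacant and $g$ is an end of the row, the path leaves $T$ through the other side at that corner, and we flip at the corner.

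Otherwise the path continues from $g$ to a vertex $r$ of the row. Let $g'$ be the next gate. If $rg'$ is occupied, replace $g$ by $g'$ and repeat. We move along the row in one direction, so this stops. If $rg'$ is vacant, both other edges at $g'$ are occupied. Then the exit at $g$, the edges $gr$ and $rg'$, and the exit at $g'$ alternate, and we flip them.

After either flip the exit at $g$ is occupied. The only edges removed are the edge by which the path left $g$ and possibly an exit of $\sigma$. The continued path could run into $P$ only through $u$. This cannot happen in case (i), because we stay in the row, or in case (ii), because $u$ has only one occupied edge inside $T$. So the path up to $g$, and the edge $E$, survive.
\end{proof}

\begin{prop}\label{prop:tilt}
Let $y=0$ and $\ell\ge2$, and suppose that $p_\ell(1_Y)\ge\ell^2F-K\log\ell$. Then there is a tile with slope $|s|\ge1/(3\ell)$ and cost at most $(K+C)\ell^{-2}\log\ell$, where $C$ depends only on $n$.
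\end{prop}
\begin{proof}
\noindent Step 1: A single block. Take a fully packed configuration in $Y$, and a shortest path $Q$ in $\Delta$ containing a gate of each side. Each endpoint of $Q$ is its only gate for at least one side. There are three sides, so one endpoint $w$ has this property for exactly one side. Call that side $\sigma_1$ and the others $\sigma_2,\sigma_3$. The other endpoint of $Q$ is a gate, but not a gate of $\sigma_1$. All gates are upward triangles, so it is not in the row of $\sigma_1$.

By case (i) of Lemma \ref{lem:port}, after at most one flip, at a point $v_1$, there is a path that enters through an exit $E_1$ of $\sigma_1$ and runs along all of $Q$. After its first vertex it visits gates of both $\sigma_2$ and $\sigma_3$. Apply case (ii) to this new configuration, separately for $j=2$ and $j=3$. After at most one more flip, at a point $v_j$ of $\sigma_j$, the edge $E_1$ is joined within $\Delta$ to an exit $E_j$ of $\sigma_j$.

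Record the numbering of the sides, the edges $E_j$, and those points $v_j$ that were used. Each $v_j$ is one of the two points next to $E_j$, so there are at most $6(3\ell)^3$ records. The record also determines which edges each flip removes. By (\ref{eq:union}), the event $Y'$ of having a certain fixed record satisfies
\[
p_\ell(1_{Y'})\ge p_\ell(1_Y)-\log\big(6(3\ell)^3\big).
\]

\medskip
\noindent Step 2: Infinite paths. Apply Lemma \ref{lem:torus} to $Y'$ with $m$ even, and view the configurations as periodic configurations in the plane. All blocks have the same record. Consequently, if the record calls for a flip at a point, the whole hexagon around each copy of that point alternates and can be flipped. Flips not in the record are skipped below.

First flip the hexagons around all points in the $G_\ell$-orbit of $v_1$. These points have the same class, so the hexagons are disjoint. This performs the first flip in every block.

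Next choose a block whose copy of $\sigma_3$ is horizontal, and attach its mirror image across $\sigma_1$. We get a rhombus whose two horizontal sides are copies of $\sigma_3$ and $\sigma_2$. Reflecting it repeatedly in its horizontal sides produces an infinite vertical column of blocks. Take the translates of this column by multiples of $(3\ell,0)$. They are disjoint, and since $m$ is even their union is invariant under $W\T$. On each horizontal side of each column, which is a copy of $\sigma_j$ with $j\in\{2,3\}$, flip the hexagon around the copy of $v_j$. These hexagons are disjoint as well.

We claim that in each block of a column, the copy of $E_1$ is now joined to the copy of $E_j$ on its horizontal side. In the two blocks sharing a horizontal side, the flip on that side is the one from Step 1. It involves no other block unless it is at a corner. A flip at a corner removes only three edges next to that corner. They are copies of a single exit different from $E_1$ and $E_j$, and they do not lie on another horizontal side of a column. So none of the required paths uses them, and the claim holds. Hence each column contains an infinite path.

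We have toggled a fixed set of edges, so the map is injective. There are at most $36m^2$ flips on the torus, and each lowers $L$ by at most $3$.

\medskip
\noindent Step 3: The slope. Disjoint noncontractible loops on a torus are homologous up to sign. Direct them all the same way, and sum over both directions of each contractible loop. There are at most $2W$ noncontractible loops, so we obtain colorings of total weight at least
\begin{equation}\label{eq:tilted}
\exp\big(18m^2(p_\ell(1_{Y'})-6\log n)-O(W)\big).
\end{equation}
Let $(b_0,b_1,b_2)$ be the change of $a$ along the period $(W,0)$. There are $m$ columns per period, so $|b_0|\ge m$. Since $b_0+b_1+b_2=0$, two of the coordinates differ by at least $m$. Adding a constant to all colors permutes the $b_i$ cyclically and preserves the weight by (\ref{eq:cyclic}). At the price of a factor $3$, we may therefore assume that $|b_2-b_1|\ge m$.

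Now forget the directions, which can only increase the weight. The height function $\eta$ changes by at least $m$ in absolute value along $(W,0)$. Keep the heaviest of the at most $2^{2W}$ boundary states of $\Pi_W$ that occur, and discard the weights of the loops crossing this boundary. This gives a tile with $|s|\ge m/W=1/(3\ell)$, whose weight still has a lower bound of the form (\ref{eq:tilted}). Since $18m^2=2W^2/\ell^2$, its cost is as claimed once $m$ is large.
\end{proof}

\section{Calculating the cost of a pyramid}\label{sect:pyramid}

Fixing the exits in the last proof cost a multiple of $\log\ell$ per block. We can afford this loss if we spread the rise of a pyramid over many scales, because $\sum_j1/\log(10^j)$ diverges.

\begin{prop}\label{prop:scale}
Let $y=0$. For every $K>0$ there is $\ell\ge10$ with $p_\ell(1_Y)<\ell^2F-K\log\ell$.
\end{prop}
\begin{proof}
Suppose not. Proposition \ref{prop:tilt} gives a constant $K'>0$ and, for each $j\ge1$, a tile with
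\[
|s_j|\ge\tfrac13\,10^{-j}\qquad\text{and cost at most}\qquad K'j\,10^{-2j}.
\]
Fix $J$ and put $h=\sum_{j\le J}1/j$. Fix also a flat tile of cost at most $\eps$, where $\eps$ will be chosen in terms of $J$. We let a parameter $R$ tend to infinity. Constants in $O(\cdot)$ may depend on these tiles.

Let $\eta_0$ be a periodic height function of the flat tile. For $k=0,1,2$, let $\eta_{j,k}$ be a periodic height function of the $j$th tile, rotated about the origin through $2\pi k/3$, and let $s_{j,k}$ be its slope. These rotations preserve classes, so the results are height functions. Put $\rho_j=10^jR/j$, choose multiples of three
\[
m_j=\frac R{7j}+O(1),\qquad c_j=|s_j|\rho_j+O(1),
\]
and define
\[
\zeta_j=\max\Big\{\eta_0,\ \min\{\eta_0+m_j,\ \eta_{j,0}+c_j,\ \eta_{j,1}+c_j,\ \eta_{j,2}+c_j\}\Big\}.
\]
This is a truncated triangular pyramid. Indeed, the function $|s_j|\rho_j+\min_ks_{j,k}\cdot v$ is positive exactly on an equilateral triangle of inradius $\rho_j$, which contains $12\rho_j^2+O(R)$ vertices. It is at least $R/(6j)$ when $|v|\le\rho_j/2$. Thus, for large $R$,
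\[
\zeta_j-\eta_0=m_j\ \text{ for }|v|\le\rho_j/2,\qquad\zeta_j-\eta_0=0\ \text{ for }|v|\ge2\rho_j+O(1).
\]
Since $\rho_{j+1}\ge5\rho_j$, at most one of these differences changes along any step. Therefore
\[
\eta^\circ=\eta_0+\sum_{j\le J}(\zeta_j-\eta_0)
\]
is a height function, and $\eta^\circ(0)=Rh/7+O(1)$.

Choose a domain $H$ of type $0$ containing the disc of radius $3\rho_J$, with $|\partial H|=O(R)$ and $|H|\le C\rho_J^2$ for an absolute constant $C$. Apply Lemma \ref{lem:clamp}. Inside $H$, this changes $\eta^\circ$ only within bounded distance of $\gamma$.

Apart from $O(R)$ vertices near $\gamma$ and the creases of the pyramid, $H$ is now covered by disjoint copies of our tiles and their rotations. Copies of the $j$th tile cover at most $12\rho_j^2+O(R)$ vertices. Refill all the copies independently. This does not change the height at the origin, which is a corner of a copy of the flat tile. The total weight obtained is at least
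\[
\exp\Big((F-\eps)|H|-\sum_{j\le J}12\rho_j^2K'j\,10^{-2j}-O(R)\Big)=\exp\big((F-\eps)|H|-12K'hR^2-O(R)\big).
\]
On the other hand, $Z^{\omega^*}_H\le Z(H)\le\exp((F+\eps)|H|+O(R))$ by (\ref{eq:upper}). Choose $\eps$ so small that $2\eps|H|\le R^2$. Then
\[
\PP^{\omega^*}_H\big(\eta(0)\ge Rh/7-O(1)\big)\ge\exp\big(-(1+12K'h)R^2-O(R)\big).
\]
Comparing with Corollary \ref{cor:tail} and letting $R\to\infty$ gives $\lambda h^2/196\le1+12K'h$. This is false for large $J$.
\end{proof}

\begin{cor}\label{cor:open}
There are $\ell\ge10$ and $y_0>0$ such that $p_\ell(1_Y)\le\ell^2F-16\log\ell$ for all $y\in[0,y_0]$.
\end{cor}
\begin{proof}
Take $K=16$ in Proposition \ref{prop:scale}. By (\ref{eq:pressure}), at $y=0$ the strict inequality already holds with $m^{-2}\log Z(m\Delta;1_Y)$ on the left, for some $m$. Now $Z(m\Delta;1_Y)$ is a polynomial in $y$, and $F$ is nondecreasing in $y$.
\end{proof}

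\section{Exponential decay}\label{sect:decay}

Fix $\ell$ and $y_0$ as in Corollary \ref{cor:open}, set $x_0=1/y_0$, and let $y\le y_0$. The grid of blocks has $\ell^2$ distinct translates by $\T$, and each upward triangle of side $\ell$ belongs to one of them.

\begin{lem}\label{lem:count}
For each vertex $u$ and each $j\ge1$ there is a family $\mathcal S$ of at most $\ell^{2+15j}$ sets, each consisting of $j$ triangles from one translate of the grid, with the following property. If $|\C_u|\ge(j+1)\ell^4$, then for some $S\in\mathcal S$ the event $Y(T)$ holds for all $T\in S$.
\end{lem}
\begin{proof}
Consider an occupied path with $\ell^2+1$ vertices, and the smallest upward lattice triangle containing its first $i$ vertices. The side of this triangle is at most $2$ for $i=1$ and exceeds $\ell$ at the end. It grows by at most one at a time, since each step crosses a single line of $\T$. So at some stage we have a triangle $T$ of side $\ell$. By minimality, this initial part of the path meets all three rows of $T$. A vertex of degree $2$ in a row is either a gate of that side or is joined to one by an occupied edge. Hence $Y(T)$ holds, and $T$ contains the first vertex of the path.

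Now put $k=(j+1)\ell^4$ and take an occupied path $u=u_1,\ldots,u_k$. For each $i\le k-\ell^2$ we obtain such a triangle containing $u_i$. Each triangle arises at most $\ell^2$ times, and there are $\ell^2$ grids. So one grid contains $j$ distinct triangles of this kind, arising from indices $i_1<\cdots<i_j$.

These triangles are determined by the grid and the vertices $u_{i_1},\ldots,u_{i_j}$. There are at most $\binom kj\le(3e\ell^4)^j$ choices for the indices. A ball of radius $d$ in the hexagonal lattice has at most $2(d+1)^2$ vertices. Given the indices, the inequality of arithmetic and geometric means therefore leaves at most $(2(k/j+1)^2)^j\le(18\ell^8)^j$ choices for the vertices. Finally, $54e\ell^{12}\le\ell^{15}$.
\end{proof}

Let $(H_R,\xi_R)$ be admissible with $|\partial H_R|/|H_R|\to0$. Fix a vertex $u$ and a subgroup $\Gamma$ of finite index in $\T$. For an event $A$ depending on finitely many edges, let $\operatorname{Av}_R(A)$ be the average of $\PP^{\xi_R}_{H_R}(A+\tau)$ over those $\tau\in\Gamma$ with $u+\tau\in H_R$.

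\begin{lem}\label{lem:density}
If $S$ consists of $j$ triangles from one translate of the grid, then
\[
\limsup_{R\to\infty}\operatorname{Av}_R\big(Y(T)\text{ for all }T\in S\big)\le e\,\ell^{-16j}.
\]
\end{lem}
\begin{proof}
Take any $t$ distinct triangles of one grid inside $H_R$. At most $|\partial H_R|$ loops cross $\partial H_R$. So the weight of a loop configuration is at most $n^{|\partial H_R|}$ times the total weight of its directed versions in the vertex model on $H_R$. Proposition \ref{prop:chess} with the labels $1$ and $1_Y$, together with Corollary \ref{cor:open} and Lemma \ref{lem:lower}, gives
\begin{equation}\label{eq:many}
\PP^{\xi_R}_{H_R}\big(Y(T)\text{ for all $t$ triangles}\big)\le\ell^{-16t}\,e^{o(|H_R|)},
\end{equation}
uniformly in the choice of triangles.

Choose a subgroup $\Gamma'\subseteq\Gamma\cap\ell\T$ of finite index such that the translates of $S$ by $\Gamma'$ are disjoint. It suffices to bound the average over each coset of $\Gamma'$. The translates of $S$ by one coset all lie in one grid. Let $N$ be the number contained in $H_R$. It is of order $|H_R|$, and only $O(|\partial H_R|)$ translates are cut by the boundary.

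Let $\theta>e\,\ell^{-16j}$ and $i=\lceil\theta N\rceil$. By (\ref{eq:many}), the probability that the event occurs for at least $i$ of the $N$ translates is at most
\[
\binom Ni\ell^{-16ji}e^{o(N)}\le\big(e\,\ell^{-16j}/\theta\big)^ie^{o(N)},
\]
which tends to zero. So the expected proportion of such translates is at most $\theta+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gibbs}]
Lemmas \ref{lem:count} and \ref{lem:density} give
\begin{equation}\label{eq:final}
\limsup_{R\to\infty}\operatorname{Av}_R\big(|\C_u|\ge(j+1)\ell^4\big)\le e\,\ell^{\,2-j}\qquad\text{for all }j\ge1.
\end{equation}
Since $\ell$ depends only on $n$, this is a bound of the form $Ce^{-ck}$. Taking $\Gamma=\T$, with $u$ first black and then white, proves Theorem \ref{thm:main}.

Now let $x<\infty$ and let $\mu$ be a Gibbs measure invariant under $\Gamma$. Take $H_R$ to be a triangle of side $R$. By invariance and the Gibbs property, $\mu(|\C_u|\ge k)$ is the mean of $\operatorname{Av}_R(|\C_u|\ge k)$ over boundary conditions sampled from $\mu$. Choose $\xi_R$ for which this quantity is at least its mean. Then (\ref{eq:final}) proves Theorem \ref{thm:gibbs}.
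\end{proof}

\section{Conclusion}

We have proved exponential decay of loop lengths for every $n>2$, at full packing and for all sufficiently large edge weights. Swapping colors along the three types of walks gives a Gaussian bound on the height, uniformly in the domain. If paths touching the three sides of a triangle had only polynomial cost at every scale, they would produce pyramids that violate this bound. The resulting estimate involves one finite triangle, which is why it survives when isolated vertices are given a small weight.

The proof does not give useful values of $x_0$ or of the decay rate. It also needs full packing for the symmetry (\ref{eq:cyclic}), so the conjecture at intermediate $x$ will require a replacement for Proposition \ref{prop:gauss}.

\section*{A: A chessboard estimate for triangles}

Reflections in the three lattice directions do not commute, so we cannot simply reflect once in each direction as one does for rectangles. Instead we change direction repeatedly, and each change doubles the runs of equal labels.

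\begin{proof}[Proof of Proposition \ref{prop:chess}]
Replacing each label $f$ by $e^{-q(f)}f$, we may assume that $q(f)=0$ and $p_\ell(f)\le0$. A {\em strip} is the set of blocks between two consecutive parallel lines of the grid.

Let $\mathcal L_0$ be the set of all labelings of the blocks of the plane. For $r\ge1$, let $\mathcal L_r$ consist of the labelings that are invariant under reflection in all grid lines of some direction, and whose labels along a strip of that direction come in constant runs of length at least $2^{r-1}$. Put
\[
\beta_r=\max\Big\{0,\ \limsup_{N\to\infty}\ \sup\frac{\log Z(\Pi;(f_T))}{2N^2}\Big\},
\]
where the supremum is over $\mathcal L_r$ and over all rhombi $\Pi$ made of $2N^2$ blocks. We can cut any finite set $U$ into rhombi of a fixed large size and a remainder of $O(|\partial U|)$ vertices. So for labelings in $\mathcal L_r$,
\begin{equation}\label{eq:cut}
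\log Z(U;(f_T))\le(\beta_r+\eps)\,|U|/\ell^2+C_{r,\eps}|\partial U|.
\end{equation}
It therefore suffices to show that $\beta_0=0$.

We first show that $\beta_r\le\beta_{r+1}$. Take a labeling in $\mathcal L_r$ and a rhombus $\Pi$ made of $2N^2$ blocks. Cut $\Pi$ into $N$ layers parallel to one of its sides. If $r\ge1$, choose a side that is not parallel to the mirror lines of the labeling. Each layer has a nonnegative transfer matrix, indexed by the states of the edges crossing its two long sides. These matrices $A_1,\ldots,A_N$ have size $3^{N\ell}$, and
\[
Z(\Pi;(f_T))=\mathbf 1^{\mathsf T}A_1\cdots A_N\mathbf 1\le3^{N\ell}\|A\|^N,
\]
where $A$ is one of largest operator norm. Reflect the infinite strip containing this layer repeatedly in its boundary lines, to get a new labeling of the plane.

The new labeling lies in $\mathcal L_{r+1}$. This is clear for $r=0$. For $r\ge1$, suppose that the old mirror lines are horizontal. The old label of a block then depends only on the horizontal coordinate of its center, which advances by $\ell/2$ at each step along a horizontal strip. Along a slanted strip it advances alternately by $0$ and $\ell/2$. So the lengths of all runs are doubled.

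The stack of $2N$ successive mirror images of our layer has $4N^2$ blocks and $O(N)$ boundary edges. Its partition function is
\[
\mathbf 1^{\mathsf T}(AA^{\mathsf T})^N\mathbf 1\ge\operatorname{tr}(AA^{\mathsf T})^N\ge\|A\|^{2N}.
\]
Applying (\ref{eq:cut}) to the stack gives $\log Z(\Pi;(f_T))\le2N^2(\beta_{r+1}+\eps)+O(N)$. Hence $\beta_r\le\beta_{r+1}$.

Finally, given $\eps>0$, choose $m$ such that $\log Z(m\Delta;f)\le\eps m^2$ for every label $f$. A labeling in $\mathcal L_r$ is constant on parallel bands of width at least $2^{r-2}\ell$. Among the images of $m\Delta$ in a large rhombus, all but a proportion $O(m2^{-r})$ thus carry a single label. By submultiplicativity,
\[
\beta_0\le\beta_r\le\eps+O(m2^{-r}).
\]
Let $r\to\infty$ and then $\eps\to0$.
\end{proof}

\end{document}
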